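\documentclass{amsart}
\usepackage[margin=2.9cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,tabularx,booktabs,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\V}{\mathcal V}\newcommand{\cH}{\mathcal H}
\newcommand{\T}{\mathcal T}\newcommand{\G}{\mathcal G}
\newcommand{\fa}{\mathfrak a}\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dom}{dom}\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\adj}{adj}\DeclareMathOperator{\re}{Re}
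\DeclareMathOperator{\im}{Im}

\title{Kato's square root problem for Stokes operators on domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the square root of the Stokes operator with bounded measurable complex coefficients and no-slip boundary conditions. We prove that on every uniform domain, in particular on every bounded Lipschitz domain, its domain is the space of solenoidal $H^1_0$ fields. This extends the whole-space theorem of L.~Haardt and P.~Tolksdorf. We also show that the result fails on some bounded domain in $\R^3$, even for constant real coefficients.

The proof adapts the John ellipsoid argument behind convex body domination of non-kernel operators to spaces of local solutions. It also yields the square root estimate for elliptic systems that degenerate according to a matrix $A_2$ weight.
\end{abstract}

\maketitle
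\tableofcontents

\section*{Notation}

\noindent
\begin{tabularx}{\textwidth}{p{0.17\textwidth}X}
\toprule
$r(B)$, $\lambda B$ & radius of an open ball $B$, and the concentric ball of radius $\lambda r(B)$;\\
$\av{F}_E$, $\av{F}_{p,E}$ & mean of $F$ over $E$, and $\av{|F|^p}_E^{1/p}$;\\
$\|F\|_E$, $\|F\|$ & unweighted $L^2$ norms over $E$ and over $\R^n$;\\
$\|u\|_{W,E}$, $\|u\|_W$ & the norms $\|W^{1/2}u\|_E$ and $\|W^{1/2}u\|$, for a matrix weight $W$;\\
$Du$ & the weighted gradient $(W^{1/2}\partial_1u,\dots,W^{1/2}\partial_nu)$;\\
$|A|$ & operator norm of a matrix $A$;\\
$\mathcal M_pF$ & $(\mathcal M|F|^p)^{1/p}$, where $\mathcal M$ is the uncentered maximal operator.\\
\bottomrule
\end{tabularx}

\medskip
Functions on subsets of $\R^n$ are extended by zero. We write $\lesssim$ and $\simeq$ for inequalities that hold up to constants depending only on the parameters of the statement being proved.

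\section{Introduction}

A closed sectorial form $\fa$, whose domain $\V$ is dense in a Hilbert space $\cH$, defines a maximal accretive operator $L$ in $\cH$. \emph{Kato's square root problem} asks whether $\dom\sqrt L=\V$. This holds for symmetric forms, but not for general ones, as A.~McIntosh showed \cite{McI72}. For elliptic systems on the whole space the answer is the following.

\begin{known}[\cite{AHLMT,AHMT}]\label{thm:A}
Let $L=-\dv A\nabla$ on $\R^n$, where $A$ is bounded, measurable and satisfies G\aa rding's inequality. Then $\dom\sqrt L=H^1$ and $\|\sqrt Lu\|\simeq\|\nabla u\|$.
\end{known}

Theorem~\ref{thm:A} was extended to Lipschitz domains \cite{AT}, to mixed boundary conditions \cite{AKM}, and to sets that are locally uniform near the Neumann boundary and have an Ahlfors--David regular Dirichlet boundary \cite{BEH}. Robin conditions and fractional operators were treated recently \cite{BeR,Ha}. Operators degenerating according to a scalar $A_2$ weight are covered by \cite{CR,ARR,AMR}. G.~Brocchi and A.~Ros\'en \cite{BR,BR2} allow certain matrix weights acting on the direction of differentiation.

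Incompressible flow leads to a nonlocal version of the problem. For a domain $O\subseteq\R^n$, $n\ge2$, put
\[
\V_O:=\{u\in H^1_0(O;\C^n):\dv u=0\},
\]
and let $\cH_O$ be the closure of $\V_O$ in $L^2$. On a bounded Lipschitz domain these are the usual spaces $H^1_{0,\sigma}$ and $L^2_\sigma$. Let $A$ be a measurable function with values in the linear maps of $\C^{n\times n}$, and suppose that for some $0<\kappa\le1$
\begin{equation}\label{eq:stokes}
\fa(u,v):=\int_OA\nabla u\cdot\overline{\nabla v},\qquad |A|\le\kappa^{-1},\qquad \re\fa(u,u)\ge\kappa\|\nabla u\|^2\quad(u\in\V_O).
\end{equation}
The associated operator $L$ in $\cH_O$ is the \emph{generalized Stokes operator}. Formally, $Lu=-\dv A\nabla u+\nabla p$, where the pressure $p$ enforces the constraint.

\begin{known}[\cite{HT}]\label{thm:B}
If $O=\R^n$ and G\aa rding's inequality holds on $H^1(\R^n;\C^n)$, then $\dom\sqrt L=\V_O$ and $\|\sqrt Lu\|\simeq\|\nabla u\|$.
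\end{known}

We know of no version of Theorem~\ref{thm:B} in the presence of a boundary, even for a ball or a half-space. The methods for elliptic systems multiply by cutoff functions, change coordinates, and use rapid off-diagonal decay of the resolvent. The constraint and the pressure obstruct each of these steps.

Our main tool comes from the theory of matrix weights. S.~Kakaroumpas, T.~H.~Nguyen and D.~Vardakis \cite{KNV} proved matrix-weighted bounds for the non-kernel operators of \cite{BFP}, assuming their $L^2$ boundedness. Building on \cite{NPTV,Hyt}, they view a local $L^p$ average of a vector-valued function as a convex body, pass to its John ellipsoid, and run a stopping time argument along an orthonormal basis of that ellipsoid. No kernel bounds are needed, and the loss is a power of the dimension. We use this idea to prove the $L^2$ bound itself. Our convex bodies lie in spaces of gradients of local solutions, and the polynomial loss is beaten by an exponential gain from interior regularity.

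\subsection{Main results}

A domain $O$ is \emph{$c$-uniform}, $c\ge1$, if any $x,y\in O$ are joined by a curve in $O$ of length at most $c|x-y|$ whose points $z$ satisfy $\dist(z,\partial O)\ge c^{-1}\min(\ell(x,z),\ell(z,y))$. Here $\ell$ denotes length along the curve. Examples include $\R^n$, half-spaces, bounded and exterior Lipschitz domains, and the von Koch snowflake.

\begin{thm}\label{thm:stokes}
Let $O\subseteq\R^n$ be $c$-uniform and assume \eqref{eq:stokes}. Then $\dom\sqrt L=\V_O$ and
\[
\|\sqrt Lu\|\simeq\|\nabla u\|\qquad(u\in\V_O),
\]
with constants depending only on $n$, $c$ and $\kappa$.
\end{thm}

Some assumption on the domain is necessary.

\begin{thm}\label{thm:counter}
There is a bounded smooth function $\Theta:(0,1)^2\to(0,\infty)$ with the following property. On $O=\{(x',x_3):x'\in(0,1)^2,\ 0<x_3<\Theta(x')\}$, the generalized Stokes operator of the form
\begin{equation}\label{eq:odd}
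\fa(u,v)=\int_O\nabla u\cdot\overline{\nabla v}+\partial_3u_2\,\overline{\partial_3v_1}-\partial_3u_1\,\overline{\partial_3v_2}
\end{equation}
satisfies $\dom\sqrt L\ne\V_O$.
\end{thm}

Theorem~\ref{thm:stokes} is a case of a more general result. Let $W$ be a $d\times d$ matrix $A_2$ weight on $\R^n$, and let $H^1_W$ be the corresponding Sobolev space of $\C^d$-valued functions (see Section~\ref{sec:setup}).

\begin{dfn}\label{dfn:loc}
A closed subspace $\V\subseteq H^1_W$ is \emph{localizable}, with constants $\sigma\ge1$ and $C_0$, if the following holds. For every ball $B$, every real $\chi\in C_c^\infty(B)$ and every $u\in\V$, there is $R\in H^1_W$ vanishing outside $\sigma B$ such that
\[
\chi u-R\in\V,\qquad \|DR\|\le C_0\|\nabla\chi\|_\infty\|u\|_{W,B}.
\]
We call $R$ a \emph{corrector} of $\chi u$.
\end{dfn}

Let $\cH$ be the closure of $\V$ in $L^2_W$. Let $L$ be the operator in $\cH$ associated with a form
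\begin{equation}\label{eq:form}
\fa(u,v):=\int ADu\cdot\overline{Dv},\qquad |A|\le\kappa^{-1},\qquad\re\fa(u,u)\ge\kappa\|Du\|^2\quad(u\in\V).
\end{equation}

\begin{thm}\label{thm:main}
If $\V$ is localizable, then $\dom\sqrt L=\V$ and $\|\sqrt Lu\|_W\simeq\|Du\|$. The constants depend only on $n,d,[W]_{A_2},\kappa,\sigma$ and $C_0$.
\end{thm}

Taking $\V=H^1_W$ and $R=0$ extends the square root estimates of \cite{CR,ARR} to matrix weights acting on the components of $u$.

\begin{cor}
Let $W\in A_2$, let $A=(A_{ij})$ satisfy \eqref{eq:form} on $H^1_W$, and let
\[
Lu=-W^{-1}\sum_{i,j}\partial_i(W^{1/2}A_{ij}W^{1/2}\partial_ju).
\]
Then $\dom\sqrt L=H^1_W$ and $\|\sqrt Lu\|_W\simeq\sum_i\|\partial_iu\|_W$.
\end{cor}

We prove Theorem~\ref{thm:main} in two steps. Write $\V(\Omega)$ for the space of $\phi\in\V$ that vanish a.e.\ outside $\Omega$. Call $h\in\V$ \emph{harmonic in $\Omega$} if $\fa(h,\phi)=0$ for all $\phi\in\V(\Omega)$, and put
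\[
\beta_u(B):=\inf\{r(B)^{-1}\|u-h\|_{W,B}:h\text{ harmonic in }B\}.
\]
The first step is an analog of Dorronsoro's theorem \cite{Dor}, with harmonic functions in place of affine ones.

\begin{thm}\label{thm:approx}
Under the assumptions of Theorem~\ref{thm:main}, for all $\rho\ge1$ and $u\in\V$,
\[
\sum_{k\in\Z}\sum_{x\in2^k\Z^n}\beta_u(B(x,\rho2^k))^2\lesssim_\rho\|Du\|^2 .
\]
\end{thm}

Its proof combines the stopping time argument of Section~\ref{sec:john} with a square function estimate for non-orthogonal projections, proved in Section~\ref{sec:proj}. The second step, in Section~\ref{sec:proof}, glues the local approximations together and replaces off-diagonal estimates by a decomposition of the test function over all larger scales. Section~\ref{sec:counter} contains the proof of Theorem~\ref{thm:counter}.

\section{Set up and local estimates}\label{sec:setup}

\subsection{Matrix weights}

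A function $W$ with positive definite $d\times d$ values is in $A_2$ if $W$ and $W^{-1}$ are locally integrable and
\[
[W]_{A_2}:=\sup_{Q\text{ cube}}\big|\av{W}_Q^{1/2}\av{W^{-1}}_Q^{1/2}\big|^2<\infty .
\]
For $e\neq0$, the scalar weights $|W^{\pm1/2}e|^2$ then have $A_2$ characteristic at most $[W]_{A_2}$ \cite{TV}. The Hilbert space $H^1_W$ consists of the weakly differentiable $u$ with $\|u\|_W+\|Du\|<\infty$. It contains no nonzero constants.

The next inequality is essentially due to J.~Isralowitz and K.~Moen \cite{IM}. We include a proof by reducing operators and the reverse H\"older inequality, as in \cite[Section 5]{KNV}.

\begin{lem}\label{lem:poincare}
There is $p\in(1,2)$, depending only on $n$ and $[W]_{A_2}$, with the following property. If $u\in H^1_W$ has mean zero on a ball $B$, or vanishes outside $B$, then
\[
\av{W^{1/2}u}_{2,B}\lesssim r(B)\av{Du}_{p,B}\le r(B)\av{Du}_{2,B}.
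\]
\end{lem}

\begin{proof}
Put $r=r(B)$ and $G=\1_B|Du|$. For a.e.\ $x\in B$, the potential estimates \cite[Lemmas 7.14 and 7.16]{GT} hold at $x$ for $\Gamma u$, simultaneously for all constant matrices $\Gamma$. Taking $\Gamma=W(x)^{1/2}$ gives
\[
|W(x)^{1/2}u(x)|\lesssim\int_B|x-y|^{1-n}\,|W(x)^{1/2}W(y)^{-1/2}|\,G(y)\,dy .
\]
By the scalar reverse H\"older inequality we can choose $p<2$ with $n/p-n/2<1$ such that, for all cubes $Q$,
\[
\av{W^{-1/2}W(x)^{1/2}}_{p',Q}\lesssim\omega_Q(x):=\big|\av{W^{-1}}_Q^{1/2}W(x)^{1/2}\big| .
\]
Moreover $\av{\omega_Q^2}_Q\le d[W]_{A_2}$. For $j\ge0$, tile $\R^n$ by cubes $Q$ of side $\ell_j=2^{1-j}r$. If $x\in Q$, the region $\ell_j/2\le|x-y|<\ell_j$ contributes at most $C\ell_j\omega_{3Q}(x)\av{G}_{p,3Q}$ to the integral. The $L^2$ norm in $x$ of this contribution is
\[
\lesssim\ell_j\Big(\sum_Q|Q|\av{G}_{p,3Q}^2\Big)^{1/2}\lesssim\ell_j^{1+n/2-n/p}\|G\|_{L^p}.
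\]
Summing over $j$ concludes the proof.
\end{proof}

\subsection{The operators}

The operator $L$ is injective and maximal accretive, and $L^*$ corresponds to the coefficients $A^*$. If $w=(1+t^2L)^{-1}g$, then testing the equation with $w$ gives
\begin{equation}\label{eq:res}
\|w\|_W+t\|Dw\|+t^2\|Lw\|_W\lesssim\|g\|_W .
\end{equation}
The space $\dom L$ is dense in $\V$ and is a core for $\sqrt L$. McIntosh's quadratic estimate for maximal accretive operators (see \cite[Chapter 7]{Haa}) states that
\begin{equation}\label{eq:quad}
\|\sqrt Lu\|_W^2\simeq\int_0^\infty\|tL(1+t^2L)^{-1}u\|_W^2\,\frac{dt}t\qquad(u\in\dom L),
\end{equation}
with constants depending only on $\kappa$.

\subsection{Solenoidal fields}

A bounded domain $\Omega$ is a \emph{John domain} with constant $\gamma>0$ if it has a point that can be reached from any other point by a curve along which the distance to $\partial\Omega$ is at least $\gamma$ times the length travelled. By \cite{ADM} (see also \cite{DRS}), every $f\in L^2(\Omega)$ with mean zero equals $\dv R$ for some $R\in H^1_0(\Omega;\C^n)$ with $\|\nabla R\|\le C(n,\gamma)\|f\|$.

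The following lemma shows that Theorem~\ref{thm:main}, with $W=I$, implies Theorem~\ref{thm:stokes}.

\begin{lem}
If $O$ is $c$-uniform, then $\V_O$ is localizable, with constants depending only on $n$ and $c$.
\end{lem}

\begin{proof}
We may assume that $E=B\cap O$ is nonempty. Let $\rho$ be its diameter, and put $\delta(z)=\min(\dist(z,\partial O),\rho)$. All curves below are as in the definition of uniformity.

Let $x_0$ be the midpoint of a curve joining two points of $E$ at distance at least $\rho/2$. Then $\delta(x_0)\ge\rho/(4c)$ and $\dist(x_0,E)\le c\rho$. Join each $x\in E$ to $x_0$ by a curve; its length is $\lesssim\rho$. Along this curve $\delta(z)\gtrsim\ell(x,z)$. On the first half this follows from the definition. On the second half $\delta(z)\gtrsim\rho$, because $\delta(z)\ge\delta(x_0)-\ell(z,x_0)$ and $\delta(z)\gtrsim\ell(z,x_0)$.

Let $\Omega$ be the union of the balls $B(z,\delta(z))$ over all points $z$ of these curves. Then $E\subseteq\Omega\subseteq O\cap\sigma B$, with $\sigma=\sigma(c)$. From a point of $B(z,\delta(z))$, go straight to $z$ and then follow the curve to $x_0$. On the segment, the distance to $\partial\Omega$ is at least the length travelled. At a later point $z'$, the length travelled is at most $\delta(z)+\ell(z,z')\le\delta(z')+2\ell(x,z')\lesssim\delta(z')$. So $\Omega$ is a John domain, with a constant depending only on $c$.

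If $u\in\V_O$, then $\dv(\chi u)=\nabla\chi\cdot u$ vanishes outside $E$ and has mean zero. The solution $R\in H^1_0(\Omega;\C^n)$ of $\dv R=\nabla\chi\cdot u$ provided by \cite{ADM} is a corrector.
\end{proof}

\subsection{Harmonic functions}

From now until the end of Section~\ref{sec:proof}, $\V$ is localizable and \eqref{eq:form} holds. The absorption argument in the next proof goes back to \cite{GM}.

\begin{lem}\label{lem:cacc}
If $h$ is harmonic in $2B$, then $\|Dh\|_B\lesssim r(B)^{-1}\|h\|_{W,2B}$.
\end{lem}

\begin{proof}
Suppose first that $h$ is harmonic in $2\sigma B$. Put $r=r(B)$, $E=r^{-1}\|h\|_{W,2B}$ and $F=\|Dh\|_{2\sigma B}$. Take $\chi\in C_c^\infty(2B)$ with $\1_B\le\chi\le1$ and $|\nabla\chi|\le2/r$. Subtracting correctors from $\chi h$ and $\chi^2h$, we get $\phi_1,\phi_2\in\V(2\sigma B)$ with $\|D\phi_j-\chi^jDh\|\lesssim E$.

Since $\fa(h,\phi_2)=0$, we have $|\int\chi^2ADh\cdot\overline{Dh}|\lesssim EF$. Hence $\kappa\|D\phi_1\|^2\le|\fa(\phi_1,\phi_1)|\lesssim EF+E^2$. Thus, for every $\eps>0$,
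\begin{equation}\label{eq:weakcacc}
\|Dh\|_B\le\eps\|Dh\|_{2\sigma B}+C_\eps r^{-1}\|h\|_{W,2B}.
\end{equation}

Now let $h$ be harmonic in $2B_0$. Let $S<\infty$ be the supremum of $r(B)\|Dh\|_B$ over the balls with $2B\subseteq2B_0$. Cover such a ball $B$ by $C(n,\sigma)$ balls $B'$ of radius $r(B)/(4\sigma)$ centered in $B$. Then $4\sigma B'\subseteq2B$, so $2\sigma B'$ competes in the supremum. Applying \eqref{eq:weakcacc} to each $B'$ gives $S\le C\eps S+C'_\eps\|h\|_{W,2B_0}$. Choose $\eps$ so that $C\eps\le1/2$.
\end{proof}

Combining the Caccioppoli and Poincar\'e inequalities in the manner of \cite{CM,Kle}, we obtain an exponential gain at the price of linearly many conditions.

\begin{lem}\label{lem:compact}
There is an integer $C_1\lesssim1$ with the following property. For every ball $B$ and every integer $j\ge1$, there are at most $C_1j$ linear functionals on $H^1_W$ such that
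\[
\av{Dh}_{2,B}\le C_12^{-j}\av{Dh}_{p,2\cdot4^jB}
\]
whenever $h$ is harmonic in $2\cdot4^jB$ and annihilated by these functionals.
\end{lem}

\begin{proof}
Let $B'=4^iB$ with $0\le i<j$. Cover $2B'$ by $O(\eps^{-n})$ balls of radius $\eps r(B')$ contained in $4B'$, with overlap bounded in terms of $n$. If $h$ has mean zero on each of them, Lemmas~\ref{lem:cacc} and~\ref{lem:poincare} give $\av{Dh}_{2,B'}\le C\eps\av{Dh}_{2,4B'}$. Fix $\eps$ with $C\eps\le1/2$, and impose these conditions for all $i$. Then $\av{Dh}_{2,B}\le2^{-j}\av{Dh}_{2,4^jB}$. Finally, require $h$ to have mean zero on $2\cdot4^jB$, and apply the two lemmas once more.
\end{proof}

\section{A stopping time argument with John ellipsoids}\label{sec:john}

\subsection{Forests and nested systems}

A \emph{forest} is a finite family $\T$ of nonempty Borel subsets of $\R^n$, any two of which are nested or disjoint. Its maximal members are \emph{roots}. Every other $Q\in\T$ has a parent $\hat Q$. We write $\ch(Q)$ for the children of $Q$, and $E_Q:=Q\setminus\bigcup_{P\in\ch(Q)}P$. The sets $E_Q$ are pairwise disjoint.

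\begin{dfn}
A \emph{nested system} is a family of subspaces $X_Q\subseteq L^2(Q;\C^\nu)$, $Q\in\T$, with $\1_QX_R\subseteq X_Q$ whenever $Q\subseteq R$. It has \emph{rank at most $m$} if there are subspaces $U_Q\subseteq X_Q$ of dimension at most $m$ such that
\begin{equation}\label{eq:test}
\sum_{Q\subseteq R}\dist(\1_Qv,U_Q)^2\le4\|v\|^2\qquad(R\in\T,\ v\in X_R).
\end{equation}
\end{dfn}

Passing to closures preserves a rank bound, and rank bounds add under orthogonal direct sums.

We use John's theorem in the following form. A complex normed space $(X,N)$ of dimension at most $m$ has a Hilbert norm $|\cdot|$ with $N\le|\cdot|\le\sqrt mN$. Its unit ball is the John ellipsoid of the unit ball of $N$. Every orthonormal basis $(e_i)$ for this norm satisfies
\begin{equation}\label{eq:john}
N(e_i)\le1,\qquad\sum_i|\xi_i|\le m\,N\Big(\sum_i\xi_ie_i\Big).
\end{equation}

\subsection{The rank bound}

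\begin{prop}\label{prop:rank}
Let $(X_Q)$ be a nested system. Let $k\ge1$ be an integer, and let $K\ge1$ and $\eta>0$ satisfy $18k^2K\sqrt\eta\le1$. Suppose that for each non-root $Q$ there is a norm $N_Q$ on $X_{\hat Q}$ such that:
\begin{enumerate}
\item $\|\1_Qv\|\le N_Q(v)$ on $X_{\hat Q}$, and $\|\1_Qv\|\le\eta N_Q(v)$ on a subspace $Z_Q\subseteq X_{\hat Q}$ of codimension at most $k$;
\item $\sum_{Q\in\mathcal S}N_Q(\1_{\hat Q}v)^2\le K^2\|v\|^2$ for all $R\in\T$, all $v\in X_R$, and all families $\mathcal S\subseteq\T$ of pairwise disjoint proper subsets of $R$.
\end{enumerate}
Then $(X_Q)$ has rank at most $3k$.
\end{prop}

\begin{proof}
Put $m=3k$. To each $Q$ we attach an ordered list of $l<m$ linearly independent vectors of $X_Q$. For $0\le a<m$, let $U_Q^a$ be the span of the first $\min(a,l)$ of them, and let $U_Q^m=X_Q$. For each non-root $Q$ we will also find $b_Q\in\{1,\dots,m\}$ such that, for $1\le a\le m$ and $v\in U^a_{\hat Q}$,
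\begin{equation}\label{eq:flag}
\1_Qv\in U_Q^a\quad\text{if }a<b_Q,\qquad\quad
\dist(\1_Qv,U_Q^{a-1})\le m\sqrt\eta\,N_Q(v)\quad\text{if }a\ge b_Q.
\end{equation}

\smallskip\noindent\textbf{Step 1: the lists.}
Roots get the empty list. Suppose that $\hat Q$ has its list. Equip the span of this list with the John norm of $N_Q$. The Gram--Schmidt process gives an orthonormal basis $e_1,e_2,\dots$ adapted to the spaces $U_{\hat Q}^a$. Go through this basis in order. \emph{Keep} $e_i$ if the distance from $\1_Qe_i$ to the span of the vectors $\1_Qe_{i'}$, with $i'<i$ and $e_{i'}$ kept, exceeds $\sqrt\eta$. Otherwise \emph{drop} it. Let $b_Q$ be the first dropped index, and let $b_Q=m$ if nothing is dropped.

Fewer than $2k$ vectors are kept. Otherwise, let $S$ be the span of the first $2k$ of them. The map $v\mapsto\1_Qv$ from $(S,|\cdot|)$ to $L^2$ is a contraction. It has norm at most $\eta$ on $S\cap Z_Q$, which has dimension at least $k$. So the product of its singular values is at most $\eta^k$. But this product equals the product of the $2k$ successive distances, which exceeds $\eta^k$.

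By (1) we may assume that $Z_Q$ is closed for $N_Q$. Apply \eqref{eq:john} to the quotient $X_{\hat Q}/Z_Q$, and lift the basis to vectors $x_i$ with $N_Q(x_i)\le2$. For every $v\in X_{\hat Q}$ there are then $\xi_i$ such that $v-\sum\xi_ix_i$ lies in $Z_Q$ and has norm at most $(1+2k)N_Q(v)$. The span $Y$ of the vectors $\1_Qx_i$ therefore has dimension at most $k$, and
\begin{equation}\label{eq:Y}
\dist(\1_Qv,Y)\le m\eta N_Q(v)\qquad(v\in X_{\hat Q}).
\end{equation}
The list of $Q$ consists of the vectors $\1_Qe_i$ with $e_i$ kept, in their order, followed by at most $k$ vectors of $Y$ chosen so that the span contains $Y$. Its length is less than $m$.

We check \eqref{eq:flag}. For $a<b_Q$ it is clear, and for $a=m$ it follows from \eqref{eq:Y}. If $b_Q\le a<m$, then at most $a-1$ of the $e_i$ with $i\le a$ are kept. Hence each $\1_Qe_i$ with $i\le a$ lies within $\sqrt\eta$ of $U_Q^{a-1}$, and \eqref{eq:john} gives the claim.

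\smallskip\noindent\textbf{Step 2: the stopping time.}
Put $U_Q=U_Q^{m-1}$. Let $\tau_R(v)$ be the square root of the left-hand side of \eqref{eq:test}; it is a seminorm on $X_R$. Let $T_a$ be the best constant in $\tau_R(v)\le T_a\|v\|$, over all $R\in\T$ and $v\in U_R^a$. Then $T_0=0$, and $T_m<\infty$ because $\T$ is finite.

Fix $1\le a\le m$ and $v\in U_R^a$. Let $\mathcal S$ consist of the maximal $Q\subsetneq R$ with $b_Q\le a$. If $a=m$, these are the children of $R$. If $a<m$, then \eqref{eq:flag} shows that $\1_Qv\in U_Q^a\subseteq U_Q$ for every $Q\subseteq R$ that is not contained in a member of $\mathcal S$. In both cases
\[
\tau_R(v)^2=\dist(v,U_R)^2+\sum_{Q\in\mathcal S}\tau_Q(\1_Qv)^2,
\]
and the first term vanishes unless $a=m$.

For $Q\in\mathcal S$ we have $\1_{\hat Q}v\in U^a_{\hat Q}$. Split $\1_Qv$ into its orthogonal projection onto $U_Q^{a-1}$ and the remainder. By \eqref{eq:flag},
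\[
\tau_Q(\1_Qv)\le T_{a-1}\|\1_Qv\|+m\sqrt\eta\,T_mN_Q(\1_{\hat Q}v).
\]
Minkowski's inequality and (2) now give $T_a\le\1_{\{a=m\}}+T_{a-1}+m\sqrt\eta KT_m$. Summing over $a$, we obtain $T_m\le1+m^2\sqrt\eta KT_m\le1+T_m/2$. Hence $T_m\le2$.
\end{proof}

\section{Square function estimates for non-orthogonal projections}\label{sec:proj}

The next result plays the role of the estimate for adapted martingales in \cite{CJS}. The idea of the proof comes from the matrix Carleson embedding theorem of A.~Culiuc and S.~Treil \cite{CT}. We add a penalty with a parameter, use convexity for some values of the parameter, and reach the value we need through polynomials of bounded degree.

\begin{prop}\label{prop:proj}
Let $(V_Q)$ be a nested system of closed subspaces, of rank at most $m$, with orthogonal projections $\pi_Q$. Let $J$ be a Hermitian $\nu\times\nu$ matrix with $|J|\le1$. Suppose that the self-adjoint operators $J_Q=\pi_QJ|_{V_Q}$ satisfy $\|J_Qv\|\ge\gamma\|v\|$, where $0<\gamma\le1$. For $f\in L^2$ put $g_Q=J_Q^{-1}\pi_Qf$. Then
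\begin{equation}\label{eq:proj}
\sum_{Q\text{ non-root}}\|g_Q-\1_Qg_{\hat Q}\|^2+\sum_Q\|g_Q\|_{E_Q}^2\le C(m,\gamma)\|f\|^2 .
\end{equation}
\end{prop}

\begin{proof}
\textbf{Step 1: the penalized problem.}
Define a positive operator $M_Q$ on $V_Q$ by
\[
\av{M_Qv,v}=\sum_{P\subseteq Q}\dist(\1_Pv,U_P)^2 .
\]
By \eqref{eq:test}, $M_Q\le4$. Put $S_Q(s)=J_Q+s(I+M_Q)$. For $s\in[2,3]$ we have $1\le S_Q(s)\le16$. Fix such an $s$, and let
\[
y_Q=S_Q(s)^{-1}\pi_Qf,\qquad\Phi_Q(v)=2\re\av{f,v}-\av{S_Q(s)v,v}\quad(v\in V_Q).
\]
Completing the square shows that $\Phi_Q(y_Q)\ge0$ and $\Phi_Q(v)\le\Phi_Q(y_Q)-\|v-y_Q\|^2$. Also,
\[
\Phi_Q(v)=\sum_{P\in\ch(Q)}\Phi_P(\1_Pv)+\int_{E_Q}\big(2\re f\cdot\bar v-(J+s)v\cdot\bar v\big)-s\dist(v,U_Q)^2 .
\]
The integrand is at most $2|f|^2-\frac12|v|^2$. Take $v=y_Q$ and sum over $Q$. The terms $\Phi_Q(y_Q)$ telescope, and we get
\begin{equation}\label{eq:bell}
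\sum_{Q\text{ non-root}}\|y_Q-\1_Qy_{\hat Q}\|^2+\frac12\sum_Q\|y_Q\|_{E_Q}^2+2\sum_Q\dist(y_Q,U_Q)^2\le2\|f\|^2 .
\end{equation}

\smallskip\noindent\textbf{Step 2: rational approximation.}
Let $\pi'_Q$ be the orthogonal projection onto $J_QU_Q$. Regard $\Sigma_Q(s)=\pi_Q'S_Q(s)|_{U_Q}$ as a square matrix, using orthonormal bases of $U_Q$ and $J_QU_Q$. Put
\[
\Delta_Q(s)=\det\Sigma_Q(s),\qquad p_Q(s)=\adj\Sigma_Q(s)\,\pi'_Qf\in U_Q .
\]
If $U_Q=\{0\}$, we set $\Delta_Q=1$ and $p_Q=0$. These are polynomials in $s$ of degree at most $m$. Since $\Sigma_Q(0)=J_Q|_{U_Q}$, we have $|\Delta_Q(0)|\ge\gamma^m$. On $[2,3]$, both $|\Delta_Q|$ and $|\adj\Sigma_Q|$ are at most $16^m$.

For $s\in[2,3]$, write $y_Q=y'+y''$ with $y'\in U_Q$ and $y''\perp U_Q$. Then $\pi_Q'f=\Sigma_Qy'+\pi'_QS_Qy''$, so that $p_Q=\Delta_Qy'+\adj\Sigma_Q\,\pi_Q'S_Qy''$. Consequently
\begin{equation}\label{eq:rat}
\|p_Q(s)-\Delta_Q(s)y_Q\|\le C(m)\dist(y_Q,U_Q).
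\end{equation}

\smallskip\noindent\textbf{Step 3: passing to $s=0$.}
Let $q(s)$ be the vector, in a finite direct sum of copies of $L^2$, whose components are
\[
\Delta_Q\pi_Qf-S_Qp_Q,\qquad\1_{E_Q}p_Q,\qquad\Delta_{\hat Q}p_Q-\Delta_Q\1_Qp_{\hat Q}.
\]
Here $Q$ ranges over $\T$, and over the non-roots in the last expression. This is a polynomial of degree at most $2m$. For $s\in[2,3]$, the first expression equals $S_Q(\Delta_Qy_Q-p_Q)$, and the third equals
\[
\Delta_{\hat Q}(p_Q-\Delta_Qy_Q)+\Delta_{\hat Q}\Delta_Q(y_Q-\1_Qy_{\hat Q})+\Delta_Q\1_Q(\Delta_{\hat Q}y_{\hat Q}-p_{\hat Q}).
\]
By \eqref{eq:bell}, \eqref{eq:rat} and the disjointness of siblings, $\|q(s)\|\le C(m)\|f\|$ on $[2,3]$. Lagrange interpolation at $2m+1$ fixed points of this interval gives $\|q(0)\|\le C(m)\|f\|$.

Put $z_Q=p_Q(0)/\Delta_Q(0)$. The last two groups of components of $q(0)$ show that \eqref{eq:proj} holds with $z_Q$ in place of $g_Q$. The first group consists of the vectors $\Delta_Q(0)J_Q(g_Q-z_Q)$, so $\sum_Q\|g_Q-z_Q\|^2\le C(m,\gamma)\|f\|^2$. Together these give \eqref{eq:proj}.
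\end{proof}

\section{The square root estimate}\label{sec:proof}

\subsection{From balls to forests}

Let $\lambda\ge2$. A family of balls is \emph{$\lambda$-separated} if any two distinct members either have radii differing by a factor of at least $4\lambda$, or have the same radius $r$ and centers at distance at least $4\lambda r$. The following construction is a variant of the cores in \cite{Sch}.

\begin{lem}\label{lem:forest}
For a finite $\lambda$-separated family of balls there are open sets $Q_B$ with $B\subseteq Q_B\subseteq2B$ and the following property. If $B'\ne B$ and $r(B')\le r(B)$, then either $Q_{B'}\cap Q_B=\emptyset$, or $r(B')<r(B)$ and $\lambda B'\subseteq Q_B$.
\end{lem}

\begin{proof}
We claim that, for each radius $r$ in the family, the components of $\bigcup_{r(B')\le r}\lambda B'$ have diameter at most $3\lambda r$. By induction, the components of $G_r:=\bigcup_{r(B')<r}\lambda B'$ have diameter at most $3r/4$. The balls $\lambda B$ with $r(B)=r$ are at distance at least $2\lambda r$ from each other, so no component of $G_r$ meets two of them. The new components thus have diameter at most $2\lambda r+3r/2\le3\lambda r$, which proves the claim.

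Let $Q_B$ be the union of $B$ and the components of $G_{r(B)}$ that meet $B$. Then $Q_B\subseteq2B$, so sets coming from distinct balls of equal radius are disjoint. If $r(B')<r(B)$, then $Q_{B'}\subseteq\lambda B'$, and $\lambda B'$ lies in one component of $G_{r(B)}$. That component is either contained in $Q_B$ or disjoint from it.
\end{proof}

\subsection{Harmonic approximation}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
Let $p$ and $C_1$ be as in Lemmas~\ref{lem:poincare} and~\ref{lem:compact}, and put $K=2+\|\mathcal M_p\|_{L^2\to L^2}$. Fix $j$ so large that $k=C_1j$ and $\eta=2^{n/2}C_12^{-j}$ satisfy $18k^2K\sqrt\eta\le1$. Put $\lambda=4^{j+1}$.

Sorting the generations and the lattice points into residue classes, we split the balls in the theorem into boundedly many $\lambda$-separated families. So it suffices to treat a finite $\lambda$-separated family. Let $\T$ be the forest given by Lemma~\ref{lem:forest}. Write $B_Q$ for the ball of $Q\in\T$, and $r_Q$ for its radius.

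\smallskip\noindent\textbf{Step 1: bounded rank.}
The spaces $X_Q=\{\1_QDh:h\text{ harmonic in }Q\}$ form a nested system. For $v\in X_{\hat Q}$ put
\[
N_Q(v)=\|\1_Qv\|+|B_Q|^{1/2}\av{v}_{p,\lambda B_Q}+(\#\T)^{-1/2}\|v\|.
\]
Since $Q\subseteq2B_Q$ and $\lambda B_Q\subseteq\hat Q$, Lemma~\ref{lem:compact} applied to $2B_Q$ gives hypothesis (1) of Proposition~\ref{prop:rank}. The middle term of $N_Q(v)$ is at most $\|\mathcal M_pv\|_{B_Q}$, and $B_Q\subseteq Q$. This gives hypothesis (2). Hence $(X_Q)$ has rank at most $3k$.

The same holds for the system $(Y_Q)$ defined in the same way from the form $\fa_0(u,v)=\av{Du,Dv}$. So the spaces $V_Q=\overline{X_Q}\oplus\overline{Y_Q}\subseteq L^2(Q;\C^{2nd})$ form a system of rank at most $6k$.

\smallskip\noindent\textbf{Step 2: the projections.}
Let $J(x,y)=(y,x)$. Then $J_Q(x,y)=(\pi_Xy,\pi_Yx)$, where $\pi_X$ and $\pi_Y$ are the orthogonal projections onto $\overline{X_Q}$ and $\overline{Y_Q}$.

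By Lemma~\ref{lem:poincare} and the Lax--Milgram lemma, every coset of $\V(Q)$ in $\V$ contains exactly one $\fa$-harmonic function $h$ and one $\fa_0$-harmonic function $z$ in $Q$. Put $x=\1_QDh$ and $y=\1_QDz$. Since $x-y=D(h-z)\perp Y_Q$, we have $y=\pi_Yx$. Moreover,
\[
\kappa\|x-y\|^2\le|\fa(h-z,h-z)|=|\fa(z,h-z)|\le\kappa^{-1}\|y\|\,\|x-y\|.
\]
Hence $\|\pi_Yx\|=\|y\|\ge\gamma\|x\|$, with $\gamma=(1+\kappa^{-2})^{-1}$. Also $\|\pi_Xy\|\,\|x\|\ge\av{y,x}=\|y\|^2$, so $\|\pi_Xy\|\ge\gamma\|y\|$. All elements of $X_Q$ and $Y_Q$ arise in this way, so Proposition~\ref{prop:proj} applies.

Let $h_Q$ be the $\fa$-harmonic function in $Q$ with $w_Q:=u-h_Q\in\V(Q)$. For $f=(0,Du)$, the relation $Dw_Q\perp Y_Q$ shows that $g_Q=(\1_QDh_Q,0)$. Put
\[
d_Q=w_Q-\sum_{P\in\ch(Q)}w_P\in\V(Q).
\]
Then $Dd_Q$ equals $Du-Dh_Q$ on $E_Q$, and $Dh_P-Dh_Q$ on each child $P$. So \eqref{eq:proj} yields
\[
\sum_Q\|Dd_Q\|^2\lesssim\|Du\|^2 .
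\]

\smallskip\noindent\textbf{Step 3: summation.}
By Lemma~\ref{lem:poincare}, $\|d_Q\|_W\lesssim r_Q\|Dd_Q\|$. The children of $Q$ are disjoint and satisfy $r_P\le r_Q/2$. Therefore
\[
r_Q^{-2}\|w_Q\|_W^2\le C\|Dd_Q\|^2+\frac12\sum_{P\in\ch(Q)}r_P^{-2}\|w_P\|_W^2 .
\]
Sum over $Q$ and absorb the last term. Since $\beta_u(B_Q)\le r_Q^{-1}\|w_Q\|_W$, the proof is complete.
\end{proof}

\subsection{Gluing the local approximations}

\begin{lem}\label{lem:glue}
For every $u\in\V$ there are $v_k\in\V$ and $\delta_k\ge0$, $k\in\Z$, with $\sum_k\delta_k^2\lesssim\|Du\|^2$ and
\[
\|u-v_k\|_W\lesssim2^k\delta_k,\qquad|\fa(v_k,w)|\lesssim\delta_k\big(\|Dw\|+2^{-k}\|w\|_W\big)\quad(w\in\V).
\]
\end{lem}

\begin{proof}
Let $\G_k$ index the balls $B_\alpha$ of radius $\sqrt n\,2^k$ centered in $2^k\Z^n$. Let $\chi_\alpha\in C_c^\infty(B_\alpha)$, $\alpha\in\G_k$, be a partition of unity with $|\nabla\chi_\alpha|\lesssim2^{-k}$. Put $B_\alpha^*=(2\sigma+3)B_\alpha$. By Theorem~\ref{thm:approx}, there are functions $h_\alpha$, harmonic in $B_\alpha^*$, such that
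\[
\eps_k^2:=2^{-2k}\sum_{\alpha\in\G_k}\|u-h_\alpha\|_{W,B_\alpha^*}^2\qquad\text{satisfies}\qquad\sum_k\eps_k^2\lesssim\|Du\|^2 .
\]
All sums over $\G_k$ below have bounded overlap. They converge in $H^1_W$ by Lemmas~\ref{lem:poincare} and~\ref{lem:cacc}.

\smallskip\noindent\textbf{Step 1: the functions $v_k$.}
Let $\widetilde R_\alpha$ be a corrector of $\chi_\alpha(h_\alpha-u)$, and put
\[
v_k=u+\sum_{\alpha\in\G_k}\big(\chi_\alpha(h_\alpha-u)-\widetilde R_\alpha\big)=\sum_{\alpha\in\G_k}\chi_\alpha h_\alpha-\sum_{\alpha\in\G_k}\widetilde R_\alpha\in\V .
\]
Then $\|D\sum\widetilde R_\alpha\|\lesssim\eps_k$ and $\|u-v_k\|_W\lesssim2^k\eps_k$. If $\beta\in\G_k$ and $B_\beta$ meets $2\sigma B_\alpha$, then $2B_\beta\subseteq B^*_\alpha\cap B_\beta^*$, so Lemma~\ref{lem:cacc} applies to $h_\beta-h_\alpha$ on $B_\beta$. Writing $v_k-h_\alpha=\sum_\beta\chi_\beta(h_\beta-h_\alpha)-\sum_\beta\widetilde R_\beta$, we obtain
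\begin{equation}\label{eq:near}
\sum_{\alpha\in\G_k}\|D(v_k-h_\alpha)\|_{2\sigma B_\alpha}^2\lesssim\eps_k^2 .
\end{equation}
This has two consequences. First, if $\phi_\alpha\in\V(2\sigma B_\alpha)$, then $\fa(h_\alpha,\phi_\alpha)=0$, and so
\begin{equation}\label{eq:atoms}
\Big|\fa\Big(v_k,\sum_{\alpha\in\G_k}\phi_\alpha\Big)\Big|\lesssim\eps_k\Big(\sum_{\alpha\in\G_k}\|D\phi_\alpha\|^2\Big)^{1/2}.
\end{equation}
Second, each $B_\alpha$ with $\alpha\in\G_k$ lies in some $B_{\alpha'}$ with $\alpha'\in\G_{k+1}$. Applying Lemma~\ref{lem:cacc} to $h_\alpha-h_{\alpha'}$ on $B_\alpha$, and using \eqref{eq:near} at both scales, we get
\begin{equation}\label{eq:steps}
\|D(v_k-v_{k+1})\|\lesssim\eps_k+\eps_{k+1}.
\end{equation}

\smallskip\noindent\textbf{Step 2: decomposing the test function.}
Let $w\in\V$, and let $R_\alpha$ be a corrector of $\chi_\alpha w$. Put
\[
w_j=\sum_{\alpha\in\G_j}R_\alpha=w-\sum_{\alpha\in\G_j}(\chi_\alpha w-R_\alpha)\in\V .
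\]
Then $\|Dw_j\|\lesssim2^{-j}\|w\|_W$. By \eqref{eq:atoms},
\begin{equation}\label{eq:first}
|\fa(v_k,w-w_k)|\lesssim\eps_k\big(\|Dw\|+2^{-k}\|w\|_W\big).
\end{equation}

For $\alpha\in\G_j$ and $\beta\in\G_{j+1}$ with $B_\alpha\cap B_\beta\neq\emptyset$, let $R_{\alpha\beta}$ be a corrector of $\chi_\alpha\chi_\beta w$ relative to the ball $B_\alpha$. Put
\[
\phi_\alpha=R_\alpha-\sum_\beta R_{\alpha\beta},\qquad\phi_\beta=R_\beta-\sum_\alpha R_{\alpha\beta}.
\]
Since $\phi_\alpha=\sum_\beta(\chi_\alpha\chi_\beta w-R_{\alpha\beta})-(\chi_\alpha w-R_\alpha)$, we have $\phi_\alpha\in\V(2\sigma B_\alpha)$. In the same way $\phi_\beta\in\V(2\sigma B_\beta)$. Moreover,
\[
w_j-w_{j+1}=\sum_\alpha\phi_\alpha-\sum_\beta\phi_\beta,\qquad\sum_\alpha\|D\phi_\alpha\|^2+\sum_\beta\|D\phi_\beta\|^2\lesssim2^{-2j}\|w\|_W^2 .
\]
For $j\ge k$, use \eqref{eq:steps} to replace $v_k$ by $v_j$ in the first sum and by $v_{j+1}$ in the second. Then \eqref{eq:atoms} gives
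\[
|\fa(v_k,w_j-w_{j+1})|\lesssim2^{-j}\|w\|_W\sum_{i=k}^{j+1}\eps_i .
\]
Sum over $j\ge k$, note that $\fa(v_k,w_j)\to0$, and add \eqref{eq:first}. The lemma follows with $\delta_k=\sum_{i\ge k}2^{k-i}\eps_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $u\in\dom L$, $g\in\cH$ and $2^k\le t<2^{k+1}$. Put $w=(1+t^2L^*)^{-1}g$. With inner products taken in $\cH$,
\[
\av{L(1+t^2L)^{-1}u,g}=\av{u,L^*w}=\av{u-v_k,L^*w}+\fa(v_k,w).
\]
By Lemma~\ref{lem:glue} and \eqref{eq:res} for $L^*$, this is $O(t^{-1}\delta_k\|g\|_W)$. So \eqref{eq:quad} gives $\|\sqrt Lu\|_W\lesssim\|Du\|$. By density and closedness, the estimate extends to all $u\in\V$. The same argument applies to $L^*$. Hence, for $u\in\dom L$,
\[
\kappa\|Du\|^2\le|\av{\sqrt Lu,\sqrt{L^*}u}|\lesssim\|\sqrt Lu\|_W\|Du\| .
\]
Since $\dom L$ is dense both in $\V$ and in $\dom\sqrt L$, the two spaces coincide and the estimate holds on them.
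\end{proof}

\section{Failure on thin domains}\label{sec:counter}

In this section $n=3$, $W=I$, the form is \eqref{eq:odd}, and implicit constants are absolute. Note that $\re\fa(u,u)=\|\nabla u\|^2$.

In a layer of variable thickness $\theta$, a horizontal flux $q$ has dissipation of order $\int\theta^{-3}|q|^2$ and kinetic energy of order $\int\theta^{-1}|q|^2$. This is the classical lubrication limit \cite{BC}. We choose $\theta$ so that this planar model has the kind of unbounded triangular structure found in McIntosh's abstract example \cite{McI72}.

\subsection{A necessary condition}

\begin{lem}\label{lem:bessel}
Suppose that $\|\nabla u\|\le C_*\|\sqrt Lu\|$ on $\dom L$. Let $t_k=t_0e^{-k/2}$, and let $\phi_1,\dots,\phi_N\in\V_O$ satisfy
\begin{equation}\label{eq:wave}
\|\phi_k\|\lesssim t_k,\qquad|\fa(\phi_k,w)|\lesssim t_k^{-1}\|w\|+N^{-1}\|\nabla w\|\quad(w\in\V_O).
\end{equation}
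Then $\|\nabla\sum_k\phi_k\|\lesssim(1+C_*)\sqrt N$.
\end{lem}

\begin{proof}
Put $s=t_k/N$, $u_k=(1+s^2L)^{-1}\phi_k$ and $e=\phi_k-u_k=s^2Lu_k$. Then $\|e\|^2+s^2\fa(e,e)=s^2\fa(\phi_k,e)$, so \eqref{eq:wave} gives $\|e\|+s\|\nabla e\|\lesssim s/N$. Hence
\[
\|\nabla(\phi_k-u_k)\|\lesssim N^{-1},\qquad\|Lu_k\|\lesssim t_k^{-1},\qquad\|u_k\|\lesssim t_k .
\]
It follows that $\|tL(1+t^2L)^{-1}u_k\|\lesssim\min(t/t_k,t_k/t)$. The sum of these minima over $k$ is bounded uniformly in $t$, and its integral against $dt/t$ is $2N$. So \eqref{eq:quad} gives $\|\sqrt L\sum_ku_k\|\lesssim\sqrt N$, and the claim follows.
\end{proof}

\subsection{The planar construction}

Let $K=\begin{pmatrix}1&1\\-1&1\end{pmatrix}$ and $\nabla^\perp=(-\partial_2,\partial_1)$.

\begin{lem}\label{lem:planar}
For every large $N$ there are an open square $\omega\subset\R^2$, a smooth positive function $\theta$ on $\overline\omega$, and numbers $t_k=t_0e^{-k/2}$ with the following property. For $1\le k\le N$ there are real functions $\psi_k\in C_c^\infty(\omega)$, Lipschitz functions $p_k$ with compact support in $\omega$, and fields $\xi_k,\zeta_k\in L^2(\omega)$ such that
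\begin{gather}
\theta^{-3}K\nabla^\perp\psi_k=\nabla p_k+\xi_k+\zeta_k,\label{eq:darcy}\\
\int\theta^{-1}|\nabla\psi_k|^2\lesssim t_k^2,\qquad\int\theta|\xi_k|^2\lesssim t_k^{-2},\qquad\int\theta^3|\zeta_k|^2\lesssim N^{-2},\label{eq:small}\\
\int\theta^{-3}\Big|\nabla\sum_k\psi_k\Big|^2\gtrsim N^{3/2}.\label{eq:large}
\end{gather}
\end{lem}

\begin{proof}
It suffices to find compactly supported Lipschitz functions $\psi_k$ and a measurable $\theta$ bounded above and below. Indeed, we can then mollify $\psi_k$ and $\theta$ and redefine $\zeta_k$ by \eqref{eq:darcy}. All the integrals converge by dominated convergence.

\smallskip\noindent\textbf{Step 1: the upper half-plane.}
Identify $(x,y)$ with $z=x+iy$, so that $K$ is multiplication by $1-i$. Fix $\varrho\in C_c^\infty(0,1)$ with $\varrho\ge0$ and $\int\varrho=1$. Using the principal branch, put
\[
F(z)=\int\varrho(s)(s-z)^{-1/4}\,ds\qquad(y>0).
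\]
This function is smooth up to $y=0$, and $|F^{(j)}(z)|\lesssim(1+|z|)^{-1/4-j}$ for $j=0,1$. The Cauchy--Riemann equations give $K\nabla^\perp\im F=-\nabla\re((1+i)F)$. On the real axis, $F$ is real for $x\le0$, and $(1+i)F$ is purely imaginary for $x\ge1$.

Let $R=N^4$. Multiply $\im F$ and $-\re((1+i)F)$ by a standard cutoff that equals $1$ for $|z|\le R$ and vanishes for $|z|\ge2R$. Call the results $\Psi$ and $P$. Then
\begin{equation}\label{eq:plate}
\int_{y>0}|\nabla\Psi|^2\lesssim1,\qquad\int_{y>0}|K\nabla^\perp\Psi-\nabla P|^2\lesssim R^{-1/2}=N^{-2}.
\end{equation}
The traces $f=\Psi(\cdot,0)$ and $g=P(\cdot,0)$ and their derivatives are $O(1)$. Also $f=0$ on $(-\infty,0]$ and $g=0$ on $[1,\infty)$.

\smallskip\noindent\textbf{Step 2: a comb of channels.}
Let $H$ be large depending on $N$, and put $\delta=H^{-5}$ and $\Xi=\delta\Z+(0,\delta H^{-2})$. Define
\[
\alpha(x)=H^2\int_0^x\1_\Xi,\qquad\beta(x)=(1-H^{-2})^{-1}\int_0^x\1_{\R\setminus\Xi}.
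\]
Both differ from $x$ by at most $\delta$. Write $f_k(x)=f(\alpha(x)-k)$ and $g_k(x)=g(\beta(x)-k)$. Then $f_k'=O(H^2)$, and $f'_k$ vanishes off $\Xi$ and for $x<k-1$. Also $g_k'=O(1)$, $g_k'$ vanishes on $\Xi$, and $g_k=0$ for $x>k+2$.

On $\omega=(-3R,3R)^2$ we define:
\begin{center}
\begin{tabular}{lllll}
\toprule
region & & $\theta$ & $\psi_k$ & $p_k$\\
\midrule
plate & $y>0$ & $1$ & $\Psi(x-k,y)$ & $P(x-k,y)$\\
layer & $-\delta<y<0$ & $1$ & affine in $y$ & affine in $y$\\
channels & $-1<y+\delta<0$, $x\in\Xi$ & $He^x$ & $f_k(x)$ & $(1+\delta+y)g_k(x)$\\
walls & $-1<y+\delta<0$, $x\notin\Xi$ & $H^{-1}$ & $f_k(x)$ & $(1+\delta+y)g_k(x)$\\
reservoir & $y+\delta<-1$ & $H^2$ & $(2+\delta+y)_+f_k(x)$ & $0$\\
\bottomrule
\end{tabular}
\end{center}
In the layer, $\psi_k$ and $p_k$ interpolate between their values on the two sides, so their gradients there are $O(H^2)$. Put $\xi_k=-\nabla p_k=(0,-g_k)$ in the channels and $\xi_k=0$ elsewhere. Define $\zeta_k$ by \eqref{eq:darcy}, and put $t_k^2=He^{-k}$.

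\smallskip\noindent\textbf{Step 3: the estimates.}
Below, $C_N$ denotes constants independent of $H$. The set $\Xi$ has density $H^{-2}$. So the channels contribute
\[
\lesssim H^3\int_{\Xi\cap(k-1,\infty)}e^{-x}\,dx\lesssim t_k^2
\]
to $\int\theta^{-1}|\nabla\psi_k|^2$. The other regions contribute at most $C_N$, which is less than $t_N^2$ for large $H$. Next,
\[
\int\theta|\xi_k|^2\lesssim H\int_{\Xi\cap(-\infty,k+2)}e^x\,dx\lesssim t_k^{-2}.
\]
The plate contributes $O(N^{-2})$ to $\int\theta^3|\zeta_k|^2$, by \eqref{eq:plate}. The layer contributes at most $C_N\delta H^4=C_NH^{-1}$. In the channels and the reservoir the integrand is $2\theta^{-3}|\nabla\psi_k|^2$, which contributes at most $C_NH^{-1}$. In the walls it is $H^{-3}|\nabla p_k|^2$, which contributes at most $C_NH^{-3}$. So \eqref{eq:small} holds for large $H$.

Finally, let $|z-10iN|<N$. Then $|\nabla\sum_k\psi_k(z)|=|\sum_kF'(z-k)|$, and
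\[
F'(z-k)=\frac14\int\varrho(s)(s+k-z)^{-5/4}\,ds .
\]
The numbers $s+k-z$ have modulus comparable to $N$ and argument within $1/3$ of $-\pi/2$. Their powers therefore lie in a fixed acute sector, and $|\nabla\sum_k\psi_k(z)|\gtrsim N^{-1/4}$. Integrating over the disk gives \eqref{eq:large}.
\end{proof}

\subsection{Lifting to three dimensions}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
Fix $N$ and the data of Lemma~\ref{lem:planar}. For $\eps>0$, let $O$ be any open set with
\begin{equation}\label{eq:piece}
O\cap(\omega\times\R)=\{(x',x_3):x'\in\omega,\ 0<x_3<\eps\theta(x')\}.
\end{equation}
Put $\gamma(s)=3s^2-2s^3$ and $\Gamma(x)=\gamma\big(x_3/(\eps\theta(x'))\big)$. On the set \eqref{eq:piece} define
\[
\phi_k=(\phi_k',\phi_{k,3})=\eps^{3/2}\big(\partial_3\Gamma\,\nabla^\perp\psi_k,\ -\nabla_{x'}\Gamma\cdot\nabla^\perp\psi_k\big).
\]
This field is solenoidal. It vanishes on the top and bottom because $\gamma'(0)=\gamma'(1)=0$. So $\phi_k\in\V_O$.

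In the following $O(\cdot)$ terms, the constants depend on the planar data but not on $\eps$. All first derivatives of $\phi_k$ other than $\partial_3\phi_k'$ have $L^2$ norm $O(\eps)$. Since $\int_0^1(\gamma')^2=6/5$ and $\int_0^1(\gamma'')^2=12$,
\[
\|\phi_k\|^2=\frac65\eps^2\int\theta^{-1}|\nabla\psi_k|^2+O(\eps^4),\qquad
\Big\|\partial_3\sum_k\phi_k'\Big\|^2=12\int\theta^{-3}\Big|\nabla\sum_k\psi_k\Big|^2 .
\]

Let $w=(w',w_3)\in\V_O$ and $q(x')=\int w'\,dx_3$. Then $\dv q=0$ in $\omega$. Almost everywhere on $\omega$,
\begin{equation}\label{eq:flux}
|q|^2\le\eps\theta\int|w|^2\,dx_3,\qquad|q|^2\le(\eps\theta)^3\int|\partial_3w|^2\,dx_3 .
\end{equation}
Integrate by parts in $x_3$ and use $\gamma'''=-12$. This gives
\[
\fa(\phi_k,w)=\int K\partial_3\phi_k'\cdot\overline{\partial_3w'}+O(\eps)\|\nabla w\|
=12\eps^{-3/2}\int_\omega\theta^{-3}K\nabla^\perp\psi_k\cdot\bar q+O(\eps)\|\nabla w\| .
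\]
Insert \eqref{eq:darcy}. The term $\nabla p_k$ contributes nothing, because $\dv q=0$. By \eqref{eq:small} and \eqref{eq:flux}, for small $\eps$ the fields $\phi_k$ satisfy \eqref{eq:wave} with $\eps t_k$ in place of $t_k$. By \eqref{eq:large}, $\|\nabla\sum_k\phi_k\|\gtrsim N^{3/4}$. Lemma~\ref{lem:bessel} therefore forces
\begin{equation}\label{eq:blow}
1+C_*\gtrsim N^{1/4}.
\end{equation}
The threshold for $\eps$ does not depend on the part of $O$ outside $\omega\times\R$.

The best constant $C_*$ is invariant under translations and dilations of $O$. Choose small disjoint closed squares in $(0,1)^2$, one for each large $N$, accumulating only at the boundary. Over the $N$-th square place a scaled copy of the $N$-th set \eqref{eq:piece}, of height at most $1$. Extend the resulting height function to a bounded smooth positive function $\Theta$ on $(0,1)^2$.

Suppose that $\dom\sqrt L=\V_O$ for the corresponding domain $O$. Since $O$ is bounded, $L$ is invertible. The closed graph theorem then gives $\|\nabla u\|\le C_*\|\sqrt Lu\|$ for some finite $C_*$. This contradicts \eqref{eq:blow} for large $N$.
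\end{proof}

\subsection{An open question on the geometry}

Theorems~\ref{thm:stokes} and~\ref{thm:counter} do not characterize the domains on which every generalized Stokes operator has the square root property. In particular, we do not know whether all John domains have it. On those domains the divergence equation is solvable, but our local correctors may not exist.

\begin{thebibliography}{AHLMT}
\bibitem[ADM]{ADM} G.~Acosta, R.~G.~Dur\'an, M.~A.~Muschietti, \emph{Solutions of the divergence operator on John domains}, Adv. Math. 206 (2006).
\bibitem[AHLMT]{AHLMT} P.~Auscher, S.~Hofmann, M.~Lacey, A.~McIntosh, Ph.~Tchamitchian, \emph{The solution of the Kato square root problem for second order elliptic operators on $\R^n$}, Ann. of Math. 156 (2002).
\bibitem[AHMT]{AHMT} P.~Auscher, S.~Hofmann, A.~McIntosh, Ph.~Tchamitchian, \emph{The Kato square root problem for higher order elliptic operators and systems on $\R^n$}, J. Evol. Equ. 1 (2001).
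\bibitem[AMR]{AMR} P.~Auscher, A.~J.~Morris, A.~Ros\'en, \emph{Quadratic estimates for degenerate elliptic systems on manifolds with lower Ricci curvature bounds and boundary value problems}, arXiv:2209.11529.
\bibitem[ARR]{ARR} P.~Auscher, A.~Ros\'en, D.~Rule, \emph{Boundary value problems for degenerate elliptic equations and systems}, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015).
\bibitem[AT]{AT} P.~Auscher, Ph.~Tchamitchian, \emph{Square roots of elliptic second order divergence operators on strongly Lipschitz domains: $L^2$ theory}, J. Anal. Math. 90 (2003).
\bibitem[AKM]{AKM} A.~Axelsson, S.~Keith, A.~McIntosh, \emph{The Kato square root problem for mixed boundary value problems}, J. London Math. Soc. 74 (2006).
\bibitem[BC]{BC} G.~Bayada, M.~Chambat, \emph{The transition between the Stokes equations and the Reynolds equation: a mathematical proof}, Appl. Math. Optim. 14 (1986).
\bibitem[BEH]{BEH} S.~Bechtel, M.~Egert, R.~Haller-Dintelmann, \emph{The Kato square root problem on locally uniform domains}, Adv. Math. 375 (2020).
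\bibitem[BeR]{BeR} S.~Bechtel, A.~Ros\'en, \emph{The Kato square root estimate with Robin boundary conditions}, arXiv:2601.04678.
\bibitem[BFP]{BFP} F.~Bernicot, D.~Frey, S.~Petermichl, \emph{Sharp weighted norm estimates beyond Calder\'on--Zygmund theory}, Anal. PDE 9 (2016).
\bibitem[BR1]{BR} G.~Brocchi, A.~Ros\'en, \emph{The metric for matrix degenerate Kato square root operators}, arXiv:2404.09580.
\bibitem[BR2]{BR2} G.~Brocchi, A.~Ros\'en, \emph{Global quadratic estimates for degenerate elliptic operators on cylinders}, arXiv:2607.14902.
\bibitem[CJS]{CJS} R.~R.~Coifman, P.~W.~Jones, S.~Semmes, \emph{Two elementary proofs of the $L^2$ boundedness of Cauchy integrals on Lipschitz curves}, J. Amer. Math. Soc. 2 (1989).
\bibitem[CM]{CM} T.~H.~Colding, W.~P.~Minicozzi II, \emph{Harmonic functions on manifolds}, Ann. of Math. 146 (1997).
\bibitem[CR]{CR} D.~Cruz-Uribe, C.~Rios, \emph{The Kato problem for operators with weighted ellipticity}, Trans. Amer. Math. Soc. 367 (2015).
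\bibitem[CT]{CT} A.~Culiuc, S.~Treil, \emph{The Carleson embedding theorem with matrix weights}, Int. Math. Res. Not. (2019).
\bibitem[DRS]{DRS} L.~Diening, M.~R\r{u}\v{z}i\v{c}ka, K.~Schumacher, \emph{A decomposition technique for John domains}, Ann. Acad. Sci. Fenn. Math. 35 (2010).
\bibitem[Dor]{Dor} J.~R.~Dorronsoro, \emph{A characterization of potential spaces}, Proc. Amer. Math. Soc. 95 (1985).
\bibitem[GM]{GM} M.~Giaquinta, G.~Modica, \emph{Non linear systems of the type of the stationary Navier--Stokes system}, J. Reine Angew. Math. 330 (1982).
\bibitem[GT]{GT} D.~Gilbarg, N.~S.~Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, 2001.
\bibitem[Ha]{Ha} L.~Haardt, \emph{The Kato square root property for fractional elliptic operators in divergence form}, arXiv:2611.06391.
\bibitem[HT]{HT} L.~Haardt, P.~Tolksdorf, \emph{On Kato's square root property for the generalized Stokes operator}, preprint, 2024.
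\bibitem[Haa]{Haa} M.~Haase, \emph{The functional calculus for sectorial operators}, Birkh\"auser, 2006.
\bibitem[Hyt]{Hyt} T.~Hyt\"onen, \emph{Some remarks on convex body domination}, J. Math. Anal. Appl. 529 (2024).
\bibitem[IM]{IM} J.~Isralowitz, K.~Moen, \emph{Matrix weighted Poincar\'e inequalities and applications to degenerate elliptic systems}, Indiana Univ. Math. J. 68 (2019).
\bibitem[KNV]{KNV} S.~Kakaroumpas, T.~H.~Nguyen, D.~Vardakis, \emph{Matrix-weighted estimates beyond Calder\'on--Zygmund theory}, arXiv preprint, April 2024.
\bibitem[Kle]{Kle} B.~Kleiner, \emph{A new proof of Gromov's theorem on groups of polynomial growth}, J. Amer. Math. Soc. 23 (2010).
\bibitem[McI]{McI72} A.~McIntosh, \emph{On the comparability of $A^{1/2}$ and $A^{*1/2}$}, Proc. Amer. Math. Soc. 32 (1972).
\bibitem[NPTV]{NPTV} F.~Nazarov, S.~Petermichl, S.~Treil, A.~Volberg, \emph{Convex body domination and weighted estimates with matrix weights}, Adv. Math. 318 (2017).
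\bibitem[Sch]{Sch} R.~Schul, \emph{Subsets of rectifiable curves in Hilbert space---the analyst's TSP}, J. Anal. Math. 103 (2007).
\bibitem[TV]{TV} S.~Treil, A.~Volberg, \emph{Wavelets and the angle between past and future}, J. Funct. Anal. 143 (1997).
\end{thebibliography}

\end{document}
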